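\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{deff}[theorem]{Definition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tX}{{\tilde X}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\Err}{{\rm Err}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Strichartz estimates without error terms]{Strichartz and local smoothing estimates without error terms for asymptotically flat Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Marzuola, Metcalfe and Tataru proved global in time Strichartz and local smoothing estimates for $C^2$ long range perturbations of the Laplacian, up to a localized error term. They removed the error for operators which are both time independent and non-trapping. We treat the remaining cases. (i) For time independent operators the estimates hold outside a large ball with no error and no assumption on the trapped set. (ii) For time dependent non-trapping operators in dimension $n\ge3$, the error can be removed if and only if no limit of time translates has a generalized bound state. In particular it can be removed for slowly varying metrics. (iii) It cannot be removed for all non-trapping metrics, and in the presence of trapping an arbitrarily small time periodic perturbation can destroy the estimates in (i).
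\end{abstract}

\maketitle

\section{Introduction}

This article concerns the error term in the dispersive estimates of Marzuola, Metcalfe and Tataru \cite{MMT}. Let
\[
A(t,x,D)=D_ia^{ij}(t,x)D_j+b^i(t,x)D_i+D_ib^i(t,x)+c(t,x)
\]
be a uniformly elliptic operator in $\R^n$ with real coefficients and $a^{ij}=a^{ji}$. We study the evolution
\begin{equation}\label{eq}
Pu:=(D_t+A)u=f,\qquad u(0)=u_0 .
\end{equation}

For small long range perturbations of the Laplacian, global in time local smoothing and Strichartz estimates are due to Tataru \cite{T}. For large perturbations they are proved in \cite{MMT}, either outside a ball or under a non-trapping condition, with a local $L^2_{t,x}$ norm of $u$ added to the right hand side. That term is removed in \cite{MMT} when $A$ is time independent and non-trapping. Two questions remain.

The first concerns trapping. On bounded time intervals, trapping does not affect the Strichartz estimates near spatial infinity \cite{BT}. Bouclet and Mizutani \cite{BM} obtained the global in time statement on smooth asymptotically conic manifolds, provided that the cutoff resolvent grows polynomially. This excludes, for instance, stable closed geodesics, and they ask whether the estimate survives the exponential growth that occurs in general. Estimates inside the trapping region, which need hyperbolicity, are the subject of \cite{BGH,HSTZ,Z}.

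The second concerns time dependent coefficients, and is left open in \cite[Section 1.3]{MMT}. Goldberg \cite{G} treats time periodic potentials added to the flat Laplacian. Metcalfe, Sterbenz and Tataru \cite{MST} treat wave equations with slowly varying coefficients. In the recent work \cite{OPT} on Schr\"odinger equations with time dependent coefficients, integrated local energy decay is a hypothesis. We address both questions.

\subsection{Estimates outside a ball}
Our hypotheses are those of \cite{MMT}. Set $D_0=\{|x|\le2\}$ and $D_j=\{2^j\le|x|\le2^{j+1}\}$ for $j\ge1$. Let $\la x\ra_*=\la x\ra$ if $n\ge3$ and $\la x\ra_*=\la x\ra\ln(2+|x|)$ if $n=2$. We assume that
\begin{equation}\label{ha}
\sup_{\R\times D_j}\Big[\la x\ra^2(|\partial_x^2a|+|\partial_ta|)+\la x\ra(|\partial_xa|+|b|)+|a-I|\Big]\le\kappa_j,\qquad \sum_j\kappa_j<\infty,
\end{equation}
and that $c$ and $\dv b$ are bounded, with
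\begin{equation}\label{hc}
\la x\ra_*^2(|c|+|\dv b|)\le\varepsilon\qquad\text{for }|x|\ge2^M .
\end{equation}
Here $\varepsilon$ is a small constant, and $M$ is chosen so large that also $\sum_{j\ge M}\kappa_j\le\varepsilon$.

With $S_k$ the Littlewood--Paley projections, the local smoothing norms of \cite{MMT} are equivalent to
\[
\|u\|_X^2=\sum_{k\in\mathbb Z}2^k\sup_{r\ge\max(1,2^{-k})}r^{-1}\|S_ku\|^2_{L^2_{t,x}(|x|<r)},\qquad
\|u\|_{\tX}=\|u\|_X+\|\la x\ra_*^{-1}u\|_{L^2_{t,x}} .
\]
They are equivalent to each other if $n\ge3$. Their fixed time versions are denoted by $X^0$ and $\tX^0$. For a Strichartz pair, that is $\frac2p+\frac nq=\frac n2$ with $p\ge2$ and $2\le q<\infty$, we write
\[
Y(p,q)=\tX\cap L^\infty_tL^2_x\cap L^p_tL^q_x,\qquad Y'(p,q)=\tX'+L^1_tL^2_x+L^{p'}_tL^{q'}_x .
\]
Let $\rho_R$ be a smooth radial nondecreasing cutoff which vanishes for $|x|\le2R$ and equals $1$ for $|x|\ge4R$. Put $\rho=\rho_{2^{M-1}}$. By \cite[Theorem 1.5]{MMT}, solutions of $Pu=\rho f$ satisfy
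\begin{equation}\label{mmt}
\|\rho u\|_{Y(p_1,q_1)}\lesssim\|u_0\|_{L^2}+\|f\|_{Y'(p_2,q_2)}+\|u\|_{L^2_{t,x}(|x|\le2^{M+1})},
\end{equation}
uniformly in the time interval. Our first theorem removes the last term, whatever the geodesic flow.

\begin{theorem}\label{t1}
Let $n\ge2$, and let $A$ be time independent and satisfy \eqref{ha}, \eqref{hc}.

a) Assume that zero is neither an eigenvalue nor a resonance, i.e.\ that $Av=0$ and $\|v\|_{\tX^0}<\infty$ imply $v=0$. Let $P_c=1_{[0,\infty)}(A)$. If $R$ is large enough, then for any two Strichartz pairs the solution of $Pu=\rho_Rf$, $u(0)=u_0$ satisfies
\begin{equation}\label{main}
\|\rho_RP_cu\|_{Y(p_1,q_1)}\lesssim\|u_0\|_{L^2}+\|f\|_{Y'(p_2,q_2)} .
\end{equation}

b) With no assumption at zero, for each $\tau_0>0$ and all large $R$ we have
\[
\|\rho_Re^{-itA}1_{[\tau_0,\infty)}(A)u_0\|_{Y(p,q)}\lesssim\|u_0\|_{L^2}.
\]
\end{theorem}

The double endpoint is included. Without lower order terms, flatness at infinity is the only hypothesis needed.

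\begin{corr}\label{c1}
Let $n\ge2$, and let $A=D_ia^{ij}(x)D_j$ satisfy \eqref{ha}. Then there is $R$ so that $\|e^{-itA}u_0\|_{L^p(\R;L^q(|x|>R))}\lesssim\|u_0\|_{L^2}$ for all Strichartz pairs.
\end{corr}

Conjugation by $(\det g)^{1/4}$ brings the Laplace--Beltrami operator of a smooth long range metric $g$ on $\R^n$ into our class. Hence Theorem~\ref{t1}(b) answers the question of \cite{BM} positively for such metrics. We do not consider general conic ends.

\subsection{Time dependent non-trapping metrics}
Here $n\ge3$. We let $\F$ be the set of all operators for which
\begin{itemize}
\item \eqref{ha} and \eqref{hc} hold, with fixed $(\kappa_j)$, $M$ and ellipticity constant;
\item $b$, $c$ and their first derivatives in $(t,x)$ obey a fixed bound;
\item for all $t$ and $r$, geodesic segments of the metric $a(t)^{-1}$ in $\{|x|<r\}$ have length at most $L(r)$, for a fixed function $L$.
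\end{itemize}
This set is compact under locally uniform convergence of the coefficients. The \emph{hull} of $A\in\F$ is the closure of the set of its time translates.

Let $1=\sum_{j\ge0}\chi_j$ be a smooth partition of unity, with $\chi_j(x)=\chi_1(2^{1-j}x)$ supported in $\{2^{j-1}<|x|<2^{j+1}\}$ for $j\ge1$. We define
\[
e_j(v)=4^{-j}\|\chi_jv\|_{L^2}^2+2^{-j}\|\chi_jv\|_{\dot H^{1/2}}^2,\qquad \|v\|_E^2=\sum_{j\ge0}e_j(v).
\]
This is a local smoothing norm in which the supremum over annuli is replaced by a sum. By Hardy's inequality, $\dot H^1\subset E$.

\begin{deff}
A generalized bound state of $A$ is a nonzero $v\in L^2_{loc}(\R;E)$ with $Pv=0$ such that, for some ball $B$, some $C$ and all large $T$,
\begin{equation}\label{gbs}
\int_{-T}^T\|v(t)\|_E^2\,dt\le C\int_{-T}^T\|v(t)\|^2_{L^2(B)}\,dt\le C^2T^2 .
\end{equation}
\end{deff}

Thus $v$ stays in a bounded region on average. For time independent $A$, the standing waves given by eigenfunctions and zero resonances are examples.

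\begin{theorem}\label{t2}
Let $n\ge3$ and $A\in\F$. The following are equivalent.
\begin{enumerate}
\item[(i)] Uniformly over all time intervals $[s,s']$,
\[
\|u\|_{X\cap L^\infty_tL^2_x}\lesssim\|u(s)\|_{L^2}+\|Pu\|_{X'} .
\]
\item[(ii)] For any two Strichartz pairs, uniformly over all time intervals $[s,s']$,
\[
\|u\|_{Y(p_1,q_1)}\lesssim\|u(s)\|_{L^2}+\|Pu\|_{Y'(p_2,q_2)} .
\]
\item[(iii)] No operator in the hull of $A$ has a generalized bound state.
\end{enumerate}
If $A$ is periodic in time with period $T_0$, then these are also equivalent to
\begin{enumerate}
\item[(iv)] There is no nonzero $v\in L^2_{loc}(\R;E)$ with $Pv=0$ and $v(t+T_0)=e^{i\theta}v(t)$ for some $\theta\in\R$.
\end{enumerate}
\end{theorem}

For slowly varying coefficients it is enough to examine the frozen operators.

\begin{corr}\label{c2}
Let $\mathcal K\subset\F$ be a closed set of time independent operators which have no eigenvalues and no zero resonance, for instance all those with $b=c=0$. Then there is $\delta>0$ so that (i) and (ii) hold for every $A\in\F$ such that
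\[
A(t)\in\mathcal K\quad\text{and}\quad\|\partial_t(a,b,c)(t)\|_{L^\infty}\le\delta\qquad\text{for all large }|t|.
\]
\end{corr}

The coefficients need not converge as $t\to\infty$, and their total variation in time may be infinite.

\subsection{Counterexamples}
One would like Corollary~\ref{c1} to hold for all time dependent metrics satisfying \eqref{ha}, or at least for the non-trapping ones. Both statements are false. Call $A=D_ia^{ij}(t,x)D_j$ \emph{binding} if $a$ is smooth, time periodic and equal to $I$ for large $|x|$, and if $Pu=0$ has a solution with $u_0\in L^2$ which for large $|x|$ has the form $e^{it}\phi(x)$, where $\phi$ does not have compact support. For such a solution the $L^p_tL^q_x$ norm over $[0,T]\times\{|x|>R\}$ is a positive multiple of $T^{1/p}$, for every large $R$.

\begin{theorem}\label{t3}
a) For $n\ge3$ there is a binding operator whose metrics $a(t)$ are all isometric to one non-trapping metric.

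b) For $n\ge4$ there are a time independent metric $a_0$ and binding operators whose coefficients $a_\ell$ converge to $a_0$ uniformly on $\R\times\R^n$, together with all derivatives in $t$ and $x$.
\end{theorem}

In both cases Theorem~\ref{t1}(a) applies to each frozen operator, with $P_c=I$. By (a), slow variation cannot be omitted in Corollary~\ref{c2}. By (b), it cannot replace time independence in Theorem~\ref{t1}. For $n=3$ the construction in (b) still works, with small terms $b$, $c$ in place of the perturbation of the metric.

Theorem~\ref{t1} rests on a resolvent bound between cutoffs supported far away. For smooth metrics this bound is due to Cardoso and Vodev \cite{CV}, following Burq \cite{B}; see also \cite{RT}. We prove it under \eqref{ha}, \eqref{hc} by adapting the Carleman argument of Datchev \cite{D}, whose weight is constant near infinity. The passage to Strichartz estimates uses the cutoff argument of \cite{ST}. For Theorem~\ref{t2} we apply an exterior estimate from \cite{MMT} on all dyadic scales, and then select a time at which to take a limit. Criteria in terms of the hull are classical for ordinary differential equations \cite{SS}. The examples follow the von Neumann--Wigner method of prescribing the solution first, and (a) is an exact version of Kapitza's effective potential.

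Section 2 recalls what we use from \cite{MMT}, and Section 3 contains the resolvent bound. Theorems~\ref{t1}, \ref{t2} and \ref{t3} are proved in Sections 4, 5 and 6.

\section{Notations and known estimates}

We write $B_r=\{|x|<r\}$ and $\chi_{<j}=\sum_{i<j}\chi_i$. Estimates are proved for regular data and extended by density. Their time reversed versions follow by complex conjugation.

\subsection{Embeddings and scaling}
For $\chi\in C_c^\infty(\R^n)$ the definition of $\tX$ gives
\begin{equation}\label{emb}
\|\chi u\|_{L^2_tH^{1/2}}\lesssim\|u\|_{\tX}\lesssim\|u\|_{L^2_tH^{1/2}},\qquad
\|f\|_{L^2_tH^{-1/2}}\lesssim\|f\|_{\tX'},\qquad \|\chi f\|_{\tX'}\lesssim\|f\|_{L^2_tH^{-1/2}},
\end{equation}
the last two by duality. In particular $\rho_R$ is bounded on $\tX$ and $\tX'$. Since $a$ is Lipschitz, $[A,\chi]$ maps $H^{1/2}$ to $H^{-1/2}$.

For an integer $l\ge0$ let $u^{(l)}(t,x)=2^{ln/2}u(4^lt,2^lx)$. Then $P^{(l)}u^{(l)}=4^l(Pu)^{(l)}$, where $P^{(l)}$ has the coefficients $a$, $2^lb$, $4^lc$ evaluated at $(4^lt,2^lx)$. A change of variables shows that $\|u^{(l)}\|_X\le\|u\|_X\le2^{l/2}\|u^{(l)}\|_X$. Hence
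\begin{equation}\label{scale}
\|f\|_{X'}\le\|4^lf^{(l)}\|_{X'}\le2^{l/2}\|f\|_{X'},\qquad \int e_j(u^{(l)})\,dt=\int e_{j+l}(u)\,dt\quad(j\ge1).
\end{equation}

\subsection{Exterior and non-trapping estimates}
If $v$ is supported in $\{|x|\ge2^{M+2}\}$, the error in \eqref{mmt} vanishes, so
\begin{equation}\label{ext}
\|v\|_{Y(p_1,q_1)}\lesssim\|v(0)\|_{L^2}+\|Pv\|_{Y'(p_2,q_2)} .
\end{equation}
We also use the positive commutator bound \cite[(3.3)]{MMT}, for $n\ge3$:
\begin{equation}\label{pc}
\|\rho u\|_X\lesssim\|u\|_{L^\infty_tL^2_x}+\|\rho Pu\|_{X'}+\|\la x\ra^{-2}u\|_{L^2_{t,x}} .
\end{equation}
As explained after \cite[Proposition 3.2]{MMT}, it involves the coefficients only in $\{|x|\ge2^M\}$, where it uses only their smallness. It therefore holds for $P^{(l)}$, uniformly in $l\ge0$.

Finally, by \cite[Theorem 1.13]{MMT} there is a ball $B$ so that for $A\in\F$, on any interval $[s,s']$,
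\begin{equation}\label{nt}
\|u\|_{Y(p_1,q_1)}\lesssim\|u(s)\|_{L^2}+\|Pu\|_{Y'(p_2,q_2)}+\|u\|_{L^2_tL^2(B)} .
\end{equation}
The ball and the constant are uniform over $\F$. Indeed, the only ingredient of the proof not determined by the bounds on the coefficients is the escape function. The frozen metrics form a compact set in $C^1_{loc}$, so finitely many escape functions, joined by a partition of unity in $t$, serve for all of $\F$.

\section{The exterior resolvent bound}

\begin{prop}\label{res}
Let $n\ge2$, let $A$ be time independent and satisfy \eqref{ha}, \eqref{hc}, and let $\lambda_0>0$. If $R$ is large enough and $\chi\in C_c^\infty(\Omega)$, where $\Omega=\{R<|x|<8R\}$, then
\[
\|\chi(A-z)^{-1}\chi\|_{L^2\to H^1}\lesssim1,\qquad \Re z\ge\lambda_0^2,\quad0<|\Im z|\le1 .
\]
\end{prop}

\begin{proof}
Write $z=\lambda^2+i\epsilon$ with $\lambda\ge\lambda_0$. Let $u\in H^2$ solve $(A-z)u=f$, with $f$ supported in $\Omega$. Set $r=|x|$, $\hat x=x/r$, and $\beta(r)=\kappa_j$ for $2^j\le r<2^{j+1}$. Let $\delta>0$ be small, depending only on $n$. Fix $R_0\ge2^M$ so that $\beta\le\delta/2$ for $r\ge R_0$, and take $R>4R_0$.

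\medskip
{\bf Step 1: The weights.} For $r\ge R_0$ we define $\varphi(r)\le0$ and $\mu(r)$ by
\[
\varphi'=\lambda m^2,\qquad m=\big((R/r)^{1/16}-1\big)_+,\qquad\varphi=0\ \text{ for }r\ge R,\qquad\mu^2=\lambda^2+\varphi'^2 .
\]
We have $r\varphi''=-\frac18\lambda m(1+m)$ and $r(\mu^2)'=-\frac14\lambda^2m^3(1+m)$. Therefore
\begin{equation}\label{phi}
-\tfrac12\mu^2\le r(\mu^2)'\le0,\qquad r^2\varphi''^2\le\varphi'\mu .
\end{equation}
In particular $r\mu$ is increasing. For large $R$ we thus have $(r\mu)^{-1}\le\delta/2$ for all $r\ge R_0$ and $\lambda\ge\lambda_0$, and also $(\lambda_0R)^{-1}\le\delta/2$. Let
\[
w(r)=\exp\int_{R_0}^r\alpha(s)\frac{ds}s,\qquad
\alpha(r)=\begin{cases}1,&r\le8R,\\ \delta^{-1}\big(\beta(r)+(\lambda_0r)^{-1}\big),&r>8R.\end{cases}
\]
Since $\sum\kappa_j<\infty$, the function $w$ is bounded. It is independent of $\lambda$, and
\begin{equation}\label{w}
0<w'\le\frac wr,\qquad\Big(\beta+\frac1{r\mu}\Big)\frac wr\le\delta w',\qquad(w\mu^2)'\ge\frac12w'\mu^2 .
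\end{equation}

\medskip
{\bf Step 2: The Carleman estimate.} Let $v\in H^2$ be supported in $\{r\ge R_0\}$, and set
\[
F=|\nabla v|^2+\mu^2|v|^2,\qquad Z=a^{ij}\hat x_j\partial_i,\qquad Q=wZ+\frac{(n-1)w}{2r}.
\]
Then $|Qv|\lesssim wF^{1/2}$. We claim that
\begin{equation}\label{carl}
2\Re\la e^\varphi(A-\lambda^2)e^{-\varphi}v,Qv\ra\ge\frac14\int w'F\,dx .
\end{equation}
Denote by $\Err$ any term of size $O\big(\int(\beta+(r\mu)^{-1})r^{-1}wF\,dx\big)$, with a constant depending only on $n$. By \eqref{w}, $|\Err|\lesssim\delta\int w'F\,dx$. With $L=D_ia^{ij}D_j$ we have
\[
e^\varphi(A-\lambda^2)e^{-\varphi}v=Lv-Vv+(2\varphi'Zv+hv)+e^\varphi(A-L)e^{-\varphi}v,
\]
where $V=\lambda^2+\varphi'^2a^{ij}\hat x_i\hat x_j$ and $h=\dv(a\nabla\varphi)$. We take the four terms in turn.

For the Lipschitz vector field $W=w\,a\hat x$, integration by parts gives
\[
2\Re\la Lv,W\cdot\nabla v\ra=\int2\Re\big(a^{ij}\partial_iW^k\,\partial_jv\,\partial_k\bar v\big)-\partial_k(W^ka^{ij})\,\partial_iv\,\partial_j\bar v\ dx .
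\]
Here $\partial_iW^k=w'\hat x_i\hat x_k+r^{-1}w(\delta_{ik}-\hat x_i\hat x_k)+O(\beta w/r)$. The zero order part of $Q$ contributes $\int(n-1)r^{-1}w|\nabla v|^2dx+\Err$, because $|(w/r)'|\le w/r^2$. Denoting the angular gradient by $\nabla_\top$, we obtain
\[
2\Re\la Lv,Qv\ra=\int w'|\partial_rv|^2+\Big(\frac{2w}r-w'\Big)|\nabla_\top v|^2\,dx+\Err\ge\int w'|\nabla v|^2dx+\Err .
\]
For the second term, by \eqref{phi},
\[
-2\Re\la Vv,Qv\ra=\int\Big(\dv(VW)-\frac{(n-1)w}rV\Big)|v|^2dx=\int(w\mu^2)'|v|^2dx+\Err .
\]
For the third term, \eqref{phi} gives $|h|\lesssim r^{-1}(\varphi'\mu)^{1/2}$. Hence pointwise
\[
2\Re\big((2\varphi'Zv+hv)\overline{Qv}\big)\ge4w\varphi'|Zv|^2-C\frac wr(\varphi'\mu)^{1/2}|v||Zv|-C\frac{w\mu}{r^2}|v|^2\ge-C'\frac{w\mu}{r^2}|v|^2 ,
\]
and the integral of the last expression is $\Err$. The fourth term is $O\big((\beta+(r\mu)^{-1})r^{-1}F^{1/2}\big)$ by \eqref{ha} and \eqref{hc}, so it also contributes $\Err$. Adding up and using \eqref{w}, we get \eqref{carl} for small $\delta$.

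\medskip
{\bf Step 3: The interior region.} Let $\Gamma=\{3R_0<r<4R_0\}$. We claim that
\begin{equation}\label{uc}
\|u\|_{H^1(B_{2R_0})}\le e^{K(1+\lambda)}\|u\|_{L^2(\Gamma)},
\end{equation}
with $K$ independent of $R$ and $z$. We use propagation of smallness in the following form, which follows from the Carleman estimates in \cite{H} and a chain of balls as in \cite{ARRV}. Let $\mathcal O$ be open and connected, and let $\mathcal O'\Subset\mathcal O$ and $\mathcal O''\subset\mathcal O$ be open and nonempty. Suppose that $|\partial_ig^{ij}\partial_jU|\le C_1(|U|+|\nabla U|)$ in $\mathcal O$, with $g$ real, symmetric, Lipschitz and uniformly elliptic. Then
\[
\|U\|_{L^2(\mathcal O')}\le C\|U\|_{L^2(\mathcal O'')}^\theta\|U\|_{L^2(\mathcal O)}^{1-\theta},
\]
where $C$ and $\theta\in(0,1)$ depend only on $g$, $C_1$ and the sets.

The function $U(x,y)=e^{y\sqrt z}u(x)$ solves $(A-\partial_y^2)U=0$ in $\mathcal O=B_{4R_0}\times(-2,2)$, and this equation does not contain $z$. Take $\mathcal O'=B_{3R_0}\times(-1,1)$ and $\mathcal O''=\Gamma\times(-1,1)$. Then
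\[
\|u\|_{L^2(B_{4R_0})}\le\|u\|_{L^2(\Gamma)}+\|u\|_{L^2(B_{3R_0})}\le e^{C(1+\lambda)}\|u\|_{L^2(\Gamma)}^\theta\|u\|_{L^2(B_{4R_0})}^{1-\theta}.
\]
Together with Caccioppoli's inequality this proves \eqref{uc}.

\medskip
{\bf Step 4: Conclusion.} Let $\eta$ be a cutoff which vanishes for $r\le R_0$ and equals $1$ for $r\ge2R_0$. We apply \eqref{carl} to $v=e^\varphi\eta u$, for which
\[
e^\varphi(A-\lambda^2)e^{-\varphi}v=f+i\epsilon v+e^\varphi[A,\eta]u .
\]
For $r\le4R_0$ we have $w=r/R_0$. By Cauchy--Schwarz and \eqref{uc}, the commutator therefore contributes at most
\[
\frac1{16}\int w'F\,dx+C_0e^{2\varphi(2R_0)+2K(1+\lambda)}\|u\|^2_{L^2(\Gamma)},
\]
with $C_0$ independent of $R$. On the other hand,
\[
\int w'F\,dx\ge\frac{\lambda_0^2}{R_0}e^{2\varphi(3R_0)}\|u\|^2_{L^2(\Gamma)},\qquad\varphi(3R_0)-\varphi(2R_0)\ge\lambda R_0\,m(3R_0)^2 .
\]
Since $m(3R_0)\to\infty$ as $R\to\infty$, for large $R$ the commutator is absorbed for all $\lambda\ge\lambda_0$ at once. From now on constants may depend on $R$.

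Let $G^2=\int_\Omega|\nabla u|^2+\lambda^2|u|^2dx$. Since $v=u$ in $\Omega$, we have shown that
\[
G^2\lesssim\int w'F\,dx\lesssim\|f\|_{L^2}G+|\epsilon|\,\|u\|_{L^2}\big(\|\nabla u\|_{L^2}+\lambda\|u\|_{L^2}\big).
\]
Pairing the equation with $u$ gives
\[
|\epsilon|\|u\|_{L^2}^2\le|\la f,u\ra|,\qquad\|\nabla u\|_{L^2}^2\lesssim\lambda^2\|u\|_{L^2}^2+|\la f,u\ra| .
\]
Thus the $\epsilon$ term is $O(\lambda|\la f,u\ra|)$. As $f$ is supported in $\Omega$, this is $O(\|f\|_{L^2}G)$. We conclude that $G\lesssim\|f\|_{L^2}$.
\end{proof}

\section{Time independent metrics}

\subsection{Proof of Theorem~\ref{t1}}
We begin with part (a).

\medskip
{\bf Step 1: Low energies.} We claim that for some $\tau_0\in(0,\frac12)$,
\begin{equation}\label{low}
\|(A-z)^{-1}g\|_{\tX^0}\lesssim\|\la x\ra^2g\|_{L^2},\qquad|z|\le2\tau_0,\quad\Im z\ne0 .
\end{equation}
Let $v=(A-z)^{-1}g$ with $|z|\le1$. If $\Im z>0$ we apply \eqref{ext} to $e^{-izt}\rho_{2^{M+1}}v$ on $[-T,0]$ and let $T\to\infty$. If $\Im z<0$ we reverse time. The time integrals factor out of the $\tX$ and $\tX'$ norms. Estimating the commutator and $(1-\rho_{2^{M+1}})v$ by elliptic regularity, we find
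\begin{equation}\label{low2}
\|v\|_{\tX^0}\lesssim\|\la x\ra^2g\|_{L^2}+\|v\|_{L^2(B_{2^{M+4}})} .
\end{equation}
If the claim fails, there are $z_k\to0$ and $v_k$ with $\|v_k\|_{\tX^0}=1$ and $\la x\ra^2(A-z_k)v_k\to0$ in $L^2$. A subsequence converges in $L^2_{loc}$ to some $v$ with $Av=0$ and $\|v\|_{\tX^0}\le1$. By \eqref{low2}, $v\ne0$, contrary to the hypothesis.

The negative spectrum of $A$ is discrete, with exponentially decaying eigenfunctions. Taking $g$ to be one of them in \eqref{low}, we see that there are no eigenvalues in $(-2\tau_0,0)$. Hence $I-P_c$ has finite rank. Its range consists of exponentially decaying $H^2$ functions, so $P_c$ is bounded on $Y'(p,q)$.

\medskip
{\bf Step 2: Smoothing on an annulus.} Take $R\ge2^{M+1}$ as in Proposition~\ref{res}, with $\lambda_0^2=\tau_0$. Choose a real $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $\{2R\le|x|\le4R\}$. Then
\[
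\|\chi(A-z)^{-1}P_c\chi\|_{L^2\to H^1}\lesssim1,\qquad0<|\Im z|\le\tau_0 .
\]
For $\Re z\le-\tau_0$ this follows from the spectral theorem. For $\Re z\ge-\tau_0$ the operator $(A-z)^{-1}(I-P_c)$ is uniformly bounded from $L^2$ to $H^1$, and we use Proposition~\ref{res}, or \eqref{low} and elliptic regularity. By duality and interpolation the same bound holds from $H^{-1/2}$ to $H^{1/2}$.

Let $G_+$ and $G_-=G_+^*$ be the forward and backward solution operators for $P$. Plancherel's theorem in $t$ and Kato's smoothing theorem \cite[Theorems XIII.25, XIII.30]{RS} yield
\begin{equation}\label{ann}
\|\chi G_\pm P_c\chi g\|_{L^2_tH^{1/2}}\lesssim\|g\|_{L^2_tH^{-1/2}},\qquad\|\chi e^{-itA}P_cu_0\|_{L^2_tH^{1/2}}\lesssim\|u_0\|_{L^2}.
\end{equation}

\medskip
{\bf Step 3: Strichartz estimates.} For any $u$ we have $P(\rho_Ru)=\rho_RPu+[A,\rho_R]\chi u$. Hence \eqref{ext} and \eqref{emb} give
\begin{equation}\label{glue}
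\|\rho_Ru\|_{Y(p_1,q_1)}\lesssim\|u(0)\|_{L^2}+\|Pu\|_{Y'(p_2,q_2)}+\|\chi u\|_{L^2_tH^{1/2}},
\end{equation}
and likewise for any other initial time. Applying this to $G_-P_c\chi g$ and using \eqref{ann}, we see that $\rho_RG_-P_c\chi$ maps $L^2_tH^{-1/2}$ to $Y(p_2,q_2)$. By duality, $\chi G_+P_c\rho_R$ maps $Y'(p_2,q_2)$ to $L^2_tH^{1/2}$. The same holds with the signs exchanged.

For the solution of $Pu=\rho_Rf$, this and \eqref{ann} bound $\|\chi P_cu\|_{L^2_tH^{1/2}}$ by the right side of \eqref{main}. Now \eqref{main} is \eqref{glue} applied to $P_cu$.

\medskip
For part (b), Proposition~\ref{res} and Kato's theorem on the interval $[\tau_0,\infty)$ give the second bound in \eqref{ann} with $1_{[\tau_0,\infty)}(A)$ in place of $P_c$. We conclude by \eqref{glue}. \qed

\subsection{Proof of Corollary~\ref{c1}}
If $Av=0$, Caccioppoli's inequality gives, for any constant $\gamma$,
\begin{equation}\label{cac}
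\|\nabla v\|^2_{L^2(B_{2^j})}\lesssim4^{-j}\|v-\gamma\|^2_{L^2(D_j)} .
\end{equation}
If $n\ge3$ and $\la x\ra^{-1}v\in L^2$, this forces $v=0$. Since $A\ge0$, Theorem~\ref{t1}(a) applies with $P_c=I$.

For $n=2$ the constants are resonant. Let $v_\rho$ be the average of $v$ with weight $1-\rho$, and let $Tv=1_{B_{2^{M+1}}}(v-v_\rho)$. For solutions of $Pu=0$, \cite[Theorem 1.6]{MMT} gives
\[
\|\rho u\|_{L^p_tL^q_x}\lesssim\|u_0\|_{L^2}+\|Tu\|_{L^2_{t,x}} .
\]
In view of Theorem~\ref{t1}(b) and Kato's theorem, it suffices to bound $T(A-z)^{-1}T^*$ on $L^2$ for small nonreal $z$.

Otherwise there are $z_k\to0$ and $v_k$ with $\|Tv_k\|_{L^2}=1$, such that $g_k=(A-z_k)v_k$ is supported in $B_{2^{M+1}}$, has integral zero and tends to $0$ in $L^2$. Put $\tilde v_k=v_k-(v_k)_\rho$. The local smoothing estimate \cite[Theorem 1.4]{MMT}, applied to $e^{-iz_kt}v_k$ as in Step 1, gives
\[
\|\rho\tilde v_k\|_{X^0}\lesssim\|g_k\|_{L^2}+\|Tv_k\|_{L^2}\lesssim1 .
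\]
The $X^0$ norm of a function $v$ controls its $L^2$ oscillation on every ball. It also controls $\sum_j4^{-j}\|v-v_{D_j}\|^2_{L^2(D_j)}$, where $v_{D_j}$ is the average on $D_j$; see \cite[Section 1.1]{MMT}. So $\tilde v_k$ is bounded in $L^2_{loc}$.

We have $A\tilde v_k=g_k+z_k\tilde v_k+\gamma_k$ with constants $\gamma_k$, and these are bounded, as one sees by testing. Along a subsequence we obtain a limit $v$ in $L^2_{loc}$ and a constant $\gamma_\infty$ with
\[
Av=\gamma_\infty,\qquad\|Tv\|_{L^2}=1,\qquad\sum_j4^{-j}\|v-v_{D_j}\|^2_{L^2(D_j)}<\infty .
\]
Testing with a bump function adapted to $D_j$ gives $4^j|\gamma_\infty|\lesssim1$, so $\gamma_\infty=0$. By \eqref{cac}, $v$ is constant, which contradicts $Tv\ne0$. \qed

\section{Time dependent non-trapping metrics}

The conserved mass and the $X$ norm are linked by the energy inequality
\begin{equation}\label{en}
\|u\|^2_{L^\infty_tL^2_x}\le\|u(s)\|_{L^2}^2+2\|u\|_X\|Pu\|_{X'} .
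\end{equation}
Thus a solution which nearly violates (i) has small mass compared to its $X$ norm. The next lemma shows that such a solution is controlled in the stronger norm $L^2_tE$.

\begin{lemma}\label{sum}
For $A\in\F$ and every $J$, on any time interval,
\[
\sum_{j\le J}\int e_j(u)\,dt\le C\|u\|_X^2+C_J\big(\|u\|^2_{L^\infty_tL^2_x}+\|Pu\|_{X'}^2\big),
\]
where $C$ does not depend on $J$.
\end{lemma}

\begin{proof}
For $j\le M+2$ we use \eqref{emb}. For $j=M+2+l$ we apply \eqref{pc} to $u^{(l)}$. As $\rho=1$ on the support of $\chi_{M+2}$, \eqref{emb} and \eqref{scale} give
\[
\int e_j(u)\,dt\lesssim\|\rho u^{(l)}\|_X^2\lesssim\|u\|^2_{L^\infty_tL^2_x}+2^l\|Pu\|_{X'}^2+4^{-l}\|\la2^{-l}x\ra^{-2}u\|^2_{L^2_{t,x}} .
\]
We sum in $l$, using $\sum_{l\ge0}4^{-l}\la2^{-l}x\ra^{-4}\lesssim\la x\ra^{-2}$ and $\|\la x\ra^{-1}u\|_{L^2_{t,x}}\lesssim\|u\|_X$.
\end{proof}

\subsection{Construction of a bound state}

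\begin{prop}\label{cpt}
Suppose that $A_k\in\F$ does not satisfy (i) with constant $k$. Then there are times $t_k$ so that a subsequence of $A_k(t_k+\cdot)$ converges to an operator which has a generalized bound state.
\end{prop}

\begin{proof}
{\bf Step 1: Normalization.} Let $B$ be as in \eqref{nt}. By that estimate there are functions $u_k$ on intervals $[s_k,s_k']$ with
\[
\|u_k\|_{L^2_tL^2(B)}=1,\qquad\|u_k(s_k)\|_{L^2}+\|P_ku_k\|_{X'}\to0,\qquad\|u_k\|_X\lesssim1 .
\]
By \eqref{en}, $\|u_k\|_{L^\infty_tL^2_x}\to0$. Lemma~\ref{sum} then gives $\limsup_k\sum_{j\le J}\int e_j(u_k)dt\le C$ for every $J$.

We multiply $u_k$ by $\min(1,t-s_k,s_k'-t)$ and extend it by zero to $\R$, keeping the same name. The change in $u_k$ and the new source term tend to zero in $L^2_{t,x}$. So $g_k=P_ku_k\to0$ in $L^2(\R;H^{-1/2})$, by \eqref{emb}. Choose $J_k\to\infty$ and $\eta_k\to0$ slowly enough, and set
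\[
m_k(t)=\|u_k(t)\|^2_{L^2(B)},\qquad H_k(t)=\sum_{j\le J_k}e_j(u_k(t))+\eta_k^{-1}\|g_k(t)\|^2_{H^{-1/2}} .
\]
Then
\begin{equation}\label{norm}
\int_\R m_k\,dt\to1,\qquad\int_\R H_k\,dt\lesssim1 .
\end{equation}

\medskip
{\bf Step 2: Choice of $t_k$.} Let $h_k=H_k+\la\cdot\ra^{-2}*m_k$. Let $U_k$ be the union of all bounded open intervals $I$ with $\int_Ih_k>\Lambda\int_Im_k$. A compact subset of $U_k$ is covered by finitely many such intervals, with no point lying in more than two of them. Hence $\int_{U_k}m_k\le2\Lambda^{-1}\int_\R h_k$. By \eqref{norm}, for a large $\Lambda$ independent of $k$ there is a point $t_k\notin U_k$.

We translate $t_k$ to $0$. Since $h_k>0$, we have $\int_{-1}^1m_k>0$, and we multiply $u_k$ by a constant so that this integral equals $1$. For $T\ge1$ we have $\int_{-1}^1\la\cdot\ra^{-2}*m_k\gtrsim T^{-2}\int_{-T}^Tm_k$. Therefore
\begin{equation}\label{sel}
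\int_{-T}^TH_k\,dt\le\Lambda\int_{-T}^Tm_k\,dt\lesssim\Lambda^2T^2,\qquad T\ge1 .
\end{equation}

\medskip
{\bf Step 3: The limit.} By \eqref{sel}, $u_k$ is bounded in $L^2_{loc}(\R;H^{1/2}_{loc})$ and $g_k\to0$ in $L^2_{loc}(\R;H^{-1/2})$. The equation bounds $\partial_tu_k$ in $L^2_{loc}(\R;H^{-2}_{loc})$. By the Aubin--Lions lemma, a subsequence converges strongly in $L^2_{loc}(\R^{1+n})$ to some $v$, and $\int_{-1}^1\|v\|^2_{L^2(B)}dt=1$.

We may assume that the translated operators converge to some $\tilde A\in\F$. For a test function $\psi$ we have $P_k\psi\to\tilde P\psi$ weakly in $L^2$, so $\tilde Pv=0$. Finally, \eqref{gbs} follows from \eqref{sel} by lower semicontinuity.
\end{proof}

\subsection{Proof of Theorem~\ref{t2}}
The implication (iii)$\Rightarrow$(i) is Proposition~\ref{cpt} with $A_k=A$.

\medskip
{\bf (i)$\Rightarrow$(iii).} Suppose that $\tilde A$ is in the hull and has a generalized bound state $v$, with ball $B$. From (i) we obtain, for $\psi\in C_c^\infty(\R^{1+n})$,
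\begin{equation}\label{test}
\|\psi\|_{L^2_tL^2(B)}\lesssim\|\tilde P\psi\|_{X'} .
\end{equation}
Indeed, this holds uniformly for the translates $A_k$ of $A$. If $A_k\to\tilde A$, then $(A_k-\tilde A)\psi$ is bounded in $L^2_{t,x}$ and tends to zero in $L^2_tH^{-1}$, hence in $X'$ by \eqref{emb}.

The bound \eqref{test} extends to compactly supported $\psi\in L^2_tH^{1/2}$ with $\tilde P\psi\in L^2_tH^{-1/2}$. To see this, mollify in $x$ and then in $t$. By Friedrichs' lemma and interpolation, the commutator of $\tilde A$ with a spatial mollifier tends to zero strongly as a map from $H^{1/2}$ to $H^{-1/2}$.

Take $\psi=\zeta(t/T)\chi_{<j}v$, where $\zeta\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$, and $j\ge3$ is so large that $\chi_{<j}=1$ on $B$. We use \eqref{scale} with $l=j-3$, and then \eqref{emb} on the unit scale. This gives, uniformly in $j$,
\[
\|\zeta(t/T)[\tilde A,\chi_{<j}]v\|_{X'}^2\lesssim\int_{-2T}^{2T}\sum_{|i-j|\le2}e_i(v)\,dt .
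\]
Since $\|f\|_{X'}\lesssim\|\la x\ra f\|_{L^2_{t,x}}$, we also have
\[
\|T^{-1}\zeta'(t/T)\chi_{<j}v\|_{X'}^2\lesssim16^jT^{-2}\int_{-2T}^{2T}\|v\|_E^2\,dt .
\]
Let $N(T)=\int_{-T}^T\|v\|^2_{L^2(B)}dt$, which is positive for large $T$. We average \eqref{test} over $J\le j<2J$ and use \eqref{gbs} to obtain
\[
N(T)\lesssim\big(J^{-1}+16^{2J}T^{-2}\big)N(2T).
\]
As $J$ is arbitrary, $N(2T)/N(T)\to\infty$. This contradicts $N(T)\lesssim T^2$.

\medskip
{\bf (i)$\Leftrightarrow$(ii).} Clearly (ii) implies (i). Conversely, (iii) is invariant under time reversal, so (i) also holds backward in time. Let $B$ be as in \eqref{nt}. By (i) and \eqref{nt}, the backward solution with source $g\in L^2_tL^2(B)$ and zero final data is bounded in $Y(p_2,q_2)$ by $\|g\|_{L^2_{t,x}}$. By duality,
\[
\|u\|_{L^2_tL^2(B)}\lesssim\|u(s)\|_{L^2}+\|Pu\|_{Y'(p_2,q_2)},
\]
and \eqref{nt} gives (ii).

\medskip
{\bf The periodic case.} A function as in (iv) is a generalized bound state, so (iii) implies (iv). Suppose that (i) fails, and take $u_k$, $g_k$ from Step 1 above, with $A_k=A$. Set
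\[
u_k^\theta(t)=\sum_{l\in\mathbb Z}e^{-il\theta}u_k(t+lT_0),
\]
and define $g_k^\theta$ in the same way. Then $Pu_k^\theta=g_k^\theta$ and $u_k^\theta(t+T_0)=e^{i\theta}u_k^\theta(t)$. Form $m_k^\theta$ and $H_k^\theta$ from these functions. By Parseval's identity, the averages in $\theta$ of $\int_0^{T_0}m_k^\theta$ and $\int_0^{T_0}H_k^\theta$ are the two integrals in \eqref{norm}. So there is $\theta_k\in[0,2\pi]$ with
\[
\int_0^{T_0}H_k^{\theta_k}dt<\Lambda\int_0^{T_0}m_k^{\theta_k}dt .
\]
We normalize the last integral to be $1$ and pass to the limit as in Step 3. The limit violates (iv). \qed

\subsection{Proof of Corollary~\ref{c2}}
Assume first that the conditions hold for all $t$. If no $\delta$ works, we apply Proposition~\ref{cpt} to a sequence of counterexamples with $\delta_k\to0$. The limit operator is time independent, belongs to $\mathcal K$ and has a generalized bound state. But it satisfies (i) by \cite[Theorem 1.19]{MMT}, which contradicts Theorem~\ref{t2}.

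If the conditions hold only for $|t|\ge T_1$, we apply this to $A(\max(t,T_1))$ and $A(\min(t,-T_1))$. On $[-T_1,T_1]$, (i) follows from \eqref{nt} and \eqref{en}. Joining the three intervals gives (i) for $A$.

Finally, let $b=c=0$. Then $A\ge0$, and \eqref{cac} excludes a zero eigenvalue or resonance. There are no positive eigenvalues, see \cite[Section 1.3]{MMT}. \qed

\section{Counterexamples}

\subsection{Proof of Theorem~\ref{t3}(a)}
We first construct a potential with a small time average which has a bound state. We then produce that potential by twisting the coordinates. A bar denotes the average in $t$ over $[0,2\pi]$.

\medskip
{\bf Step 1: The potential.} Let $N=n+2$ and $\Delta_N=\partial_r^2+(N-1)r^{-1}\partial_r$, so that
\[
\Delta\big(v(r)(x_1+ix_2)\big)=(\Delta_Nv)(x_1+ix_2).
\]
Take a real nonzero $\zeta\in C_c^\infty(0,\infty)$, and multiply it by a constant so that the lowest eigenvalue of $-\Delta-\zeta^2/8$ on $\R^N$ is $-1$. The ground state $\psi_0(r)$ is smooth, positive and exponentially decreasing, and $\Delta_N\psi_0=(1-\zeta^2/8)\psi_0$. For large $k$ put $\sigma=kr-t$ and
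\[
\Psi=k^{-2}r^{N-1}\psi_0^2\,\zeta\sin\sigma,\qquad\psi^2=\psi_0^2+r^{1-N}\Psi_r,\qquad S=t+\int_r^\infty\frac{\Psi_t}{2r^{N-1}\psi^2}\,dr .
\]
Then $\psi=\psi_0e^g$, where
\[
g=\tfrac12\ln\big(1+k^{-1}\zeta\cos\sigma+k^{-2}\zeta_1\sin\sigma\big)
\]
for a fixed $\zeta_1(r)$ supported in $\operatorname{supp}\zeta$. By construction $(\psi^2)_t+2r^{1-N}(r^{N-1}\psi^2S_r)_r=0$. Therefore $v=\psi e^{iS}$ solves
\[
(D_t-\Delta_N+V)v=0,\qquad V=\frac{\Delta_N\psi}\psi-S_t-S_r^2 .
\]
The potential $V$ is real and $2\pi$-periodic in $t$. It vanishes for large $r$ and is independent of $r$ near $0$. Since $\overline{S_t}=1$,
\[
\overline V=-\frac{\zeta^2}8+\Delta_N\overline g+2\frac{\psi_0'}{\psi_0}\,\overline{g_r}+\overline{g_r^2}-\overline{S_r^2},
\]
which is supported in $\operatorname{supp}\zeta$. The functions $g$, $g_r$ and $S_r$ are smooth in $(r,\sigma,k^{-1})$. At $k^{-1}=0$ they equal $0$, $-\frac12\zeta\sin\sigma$ and $0$. Averaging in $t$ amounts to averaging in $\sigma$, so $\overline V\to0$ in $C^\infty$ as $k\to\infty$.

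\medskip
{\bf Step 2: The metric.} Let
\[
A_*=D_ia_*^{ij}D_j,\qquad a_*=I+\frac{\overline V(r)}{n-1}\,(r^2I-x\otimes x).
\]
This is $-\Delta-(n-1)^{-1}\overline V\Delta_{S^{n-1}}$, so on functions $v(r)(x_1+ix_2)$ it acts as $-\Delta_N+\overline V$. We fix $k$ so large that $a_*$ is elliptic and $H_{a_*}(x\cdot\xi)\ge|\xi|^2$. Then $a_*$ is non-trapping.

The function $\Theta(t,r)=\int_0^t(V-\overline V)\,dt'$ is periodic in $t$, zero for large $r$, and independent of $r$ near $0$. Let $\Phi_t$ be the map which rotates the $(x_1,x_2)$ plane by the angle $\Theta(t,|x|)$. It is a volume preserving diffeomorphism, equal to the identity for large $|x|$. Thus $U(t)h=h\circ\Phi_t$ is unitary, and
\[
A(t)=U(t)A_*U(t)^{-1}=D_ia^{ij}(t,x)D_j,
\]
where $a(t)$ is the pullback of $a_*$ by $\Phi_t$. The function $u=U(t)\big(v\,(x_1+ix_2)\big)=e^{i\Theta}v\,(x_1+ix_2)$ satisfies
\[
(D_t+A)u=e^{i\Theta}(x_1+ix_2)\,(D_t+\Theta_t-\Delta_N+\overline V)v=0 .
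\]
For large $r$ it equals $e^{it}\psi_0(r)(x_1+ix_2)$, so $A$ is binding. \qed

\subsection{Proof of Theorem~\ref{t3}(b)}
We couple a high frequency trapped mode to a decaying solution of negative energy, so that each cancels the error made by the other. Write
\[
x=(s_1e^{i\theta},s_2e^{i\vartheta},x')\in\mathbb C^2\times\R^{n-4},\qquad y=\big(\tfrac12s_1^2-3,\ \tfrac12s_2^2-3,\ x'\big)\in\R^{n-2}.
\]
In $\{|y|<3\}$ we use the coordinates $(y,\theta,\vartheta)$, in which $dx=dy\,d\theta\,d\vartheta$. Using a cutoff in $y$ supported in $\{|y|<3\}$, we interpolate between the Euclidean symbol and $|\xi_y|^2+(1+|y|^2)\xi_\theta^2+\xi_\vartheta^2$. This gives a metric $a_0$ with
\[
A_0=D_ia_0^{ij}D_j=-\Delta_y-(1+|y|^2)\partial_\theta^2-\partial_\vartheta^2\qquad\text{for }|y|\le2 .
\]
It is invariant under rotations and reflections in $\theta$ and in $\vartheta$.

\medskip
{\bf Step 1: The two modes.} Let $\chi\in C_c^\infty(|y|<2)$ satisfy $0\le\chi\le1$, with $\chi=1$ for $|y|\le1$. For a large integer $\ell$ put $\phi_1=\chi e^{-\ell|y|^2/2}$ and $\tau=\ell^2+(n-2)\ell+1$. Then
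\[
(A_0-\tau)(e^{i\ell\theta+i\vartheta}\phi_1)=e^{i\ell\theta+i\vartheta}f_1,\qquad f_1=-[\Delta_y,\chi]e^{-\ell|y|^2/2}.
\]
The function $f_1$ is real and supported in $\{1\le|y|<2\}$.

Next fix a nonzero $f_2\in C_c^\infty(|y|<\frac12)$ with $f_2\ge0$. By symmetry,
\[
(A_0+1)^{-1}(e^{i\vartheta}f_2)=e^{i\vartheta}\phi_2,
\]
where $\phi_2$ is real and independent of $\theta$ and $\vartheta$. This solution is the unique minimizer of the associated quadratic functional, which does not increase when $\phi_2$ is replaced by $|\phi_2|$. So $\phi_2\ge0$, and the strong maximum principle gives $\phi_2>0$ wherever $s_2>0$.

With $\delta=e^{-\ell/4}$ and $\sigma=\ell\theta-(\tau+1)t$, set
\[
U=\phi_1e^{i\sigma}+\delta\phi_2,\qquad F=f_1e^{i\sigma}+\delta f_2,\qquad u=e^{i(t+\vartheta)}U .
\]
Then $(D_t+A_0)u=e^{i(t+\vartheta)}F$. For $|y|\le\frac12$ we have $\phi_1\ge e^{-\ell/8}\gg\delta$. For $1\le|y|\le2$ we have $\phi_1+|f_1|\lesssim\ell e^{-\ell/2}\ll\delta\phi_2$. Hence $U\ne0$ on the support of $F$, and $|F/U|\lesssim e^{-\ell/8}$ there.

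\medskip
{\bf Step 2: The perturbation.} Define real functions $\beta$ and $\gamma$, supported in $\operatorname{supp}f_1\cup\operatorname{supp}f_2$, by
\[
\beta=\frac{\delta(\phi_1f_2-\phi_2f_1)\cos\sigma}{\ell\,|U|^2},\qquad\gamma=-\frac{\Re(\bar UF)+2\beta\,\Im(\bar U\partial_\theta U)}{|U|^2}.
\]
We claim that
\begin{equation}\label{fix}
(D_\theta\beta+\beta D_\theta+\gamma)U=-F .
\end{equation}
Multiply by $\bar U$. The real parts agree by the choice of $\gamma$. The imaginary parts agree because
\[
\partial_\theta(\beta|U|^2)=\delta(\phi_2f_1-\phi_1f_2)\sin\sigma=\Im(\bar UF).
\]
In each of the two regions one term of $U$ dominates, so $\beta$ and $\gamma$ are $O(e^{-\ell/8})$. Each derivative in $t$ or $x$ costs at most a factor $O(\ell^2)$. Now let
\[
A_\ell=A_0+D_\theta\beta D_\vartheta+D_\vartheta\beta D_\theta+D_\vartheta\gamma D_\vartheta=D_ia_\ell^{ij}D_j .
\]
Then $a_\ell$ is time periodic and $a_\ell\to a_0$ with all derivatives. The functions $\beta$, $\gamma$ and $U$ do not depend on $\vartheta$, so $D_\vartheta$ acts as the identity in $A_\ell u$. Thus \eqref{fix} gives $(D_t+A_\ell)u=0$. For large $|x|$ we have $u=\delta e^{i(t+\vartheta)}\phi_2$, so $A_\ell$ is binding. \qed

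\medskip
For $n=3$ we delete $s_2$ and $\vartheta$, so that $y\in\R^2$ and $\tau=\ell^2+2\ell$. Then \eqref{fix} yields the same kind of solution for the operator $A_0+D_\theta\beta+\beta D_\theta+\gamma$.

\end{document}
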